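\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Ac}{A_{\mathrm{cris}}}
\newcommand{\Bc}{B_{\mathrm{cris}}}
\newcommand{\RG}{R\Gamma}
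\newcommand{\et}{\text{\'et}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{Q}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title[The $p$-adic cohomology of GIT quotients]{Rigidified Fixed Loci and the $p$-adic Cohomology of GIT Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric invariant theory; crystalline representations; strictly semistable points; rigidification}
\subjclass[2020]{14F30, 14L24, 14D23, 14H60}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over the ring of integers of a $p$-adic field, acting on a smooth scheme with projective GIT quotient $M$. We prove that the $p$-adic \'etale cohomology of the generic fiber of $M$ is crystalline in every degree. No condition is imposed on $p$ or on the stabilizers, so $M$ may be singular and its cohomology may be mixed. The same conclusion holds for the stable locus.

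The proof embeds the cohomology of $M$ into that of a finite diagram of smooth stacks, obtained by rigidifying the fixed loci of subtori. The result applies to moduli of hypersurfaces, of quiver representations, and of vector bundles of any rank and degree on a curve with good reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical background}
Let $K$ be a finite extension of $\bQ_p$ with ring of integers $\oO$. Good reduction of a variety over $K$ can be seen in its $p$-adic cohomology. If $X$ is smooth and proper over $\oO$, then the Galois representations $H^i_{\et}(X_{\Kb},\bQ_p)$ are crystalline. This was conjectured by Fontaine and proved by Faltings \cite{Fal}; later proofs include \cite{Tsu,Bei,BMS}. Faltings also treated complements of relative normal crossing divisors. For a general variety one knows only that the cohomology is potentially semistable \cite{Kis,Bei}.

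Many moduli spaces fall outside the smooth theory, because strictly semistable objects make them singular in every characteristic. They nevertheless have natural integral models. By Seshadri's extension of Geometric Invariant Theory (GIT) to a general base \cite{Ses}, they are quotients $M$ of a smooth $\oO$-scheme $Y$ by a reductive group $G$. The question we address is whether this weaker form of good reduction still forces the cohomology to be crystalline.

When the stabilizers are finite, $M$ and the smooth stack $[Y/G]$ have the same rational cohomology. The question then belongs to the $p$-adic Hodge theory of stacks, developed by Kubrak--Prikhodko \cite{KP} and Guo--Kubrak--Prikhodko \cite{GKP}. Infinite stabilizers bring two new difficulties.

First, the cohomology of $M$ is no longer pure. For example, the toric threefold whose fan is spanned by the faces of a cube is such a quotient; it has $b_3=2$, although all of its weights are even. An extension of crystalline representations need not be crystalline, as $H^1$ of a Tate curve shows. Long exact sequences attached to a stratification therefore cannot decide the question.

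Second, the known ways of removing infinite stabilizers, due to Kirwan \cite{Kir85} and Edidin--Rydh \cite{ER}, rely on their linear reductivity. This usually fails in the special fiber. For a quotient defined over a number field, one can resolve singularities in characteristic zero and spread out. That answers the question for all but finitely many primes, but gives no information about the remaining ones.

\subsection{Statement of results}
We answer the question affirmatively at every prime. Each geometric fiber of $Y_K\to M_K$ contains a unique closed orbit. Let $M_r\subseteq M_K$ be the closed subset where the stabilizer of this orbit has rank at least $r$. Thus $M_0=M_K$, and $M^s=M_0\setminus M_1$ is the stable locus.

\begin{theorem*}
Let $G$ be a reductive group scheme over $\oO$, acting on a smooth separated $\oO$-scheme $Y$ of finite type. Suppose that $Y$ has a projective quotient $M$ (Definition~\ref{def:quot}). Then, for every $i$, the following representations of $\mathrm{Gal}(\Kb/K)$ are crystalline:
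\begin{enumerate}
\item \emph{[Theorem~\ref{thm:main}]} the cohomology $H^i_{\et}(M_{\Kb},\bQ_p)$;
\item \emph{[Theorem~\ref{thm:main}, Corollary~\ref{cor:stable}]} the groups $H^i_{\et,c}((M_a\setminus M_b)_{\Kb},\bQ_p)$ for all $0\le a<b$, and the cohomology $H^i_{\et}(M^s_{\Kb},\bQ_p)$ of the stable locus;
\item \emph{[Proposition~\ref{prop:IH}]} the intersection cohomology $IH^i(M_{\Kb},\bQ_p)$.
\end{enumerate}
\end{theorem*}

In particular, the moduli spaces of semistable and of stable bundles of any rank and degree on a curve with good reduction have crystalline cohomology (Corollary~\ref{cor:examples}).

To our knowledge, (1) and (2) were not known in the presence of infinite stabilizers. We have not seen them stated as a conjecture. Part (3) concerns pure representations and is much easier. It follows the method of \cite{Kir86} and is included for completeness.

\subsection{The case of a one-dimensional torus and sketch of proof}
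Suppose that $G=\mathbb{G}_m$. The map $[Y/G]\to M$ is a rational cohomology isomorphism away from the fixed locus $Y^G$, and its fibers over $Y^G$ have the cohomology of $BG$. Consequently, over $\Kb$, the space $M$ has the rational cohomology of the homotopy pushout of
\[
[Y/G]\longleftarrow Y^G\times BG\longrightarrow Y^G .
\]
The arrow on the right is a rigidification: it removes the group $G$ from the stabilizers. All three terms are smooth over $\oO$, and each has a projective moduli space.

For general $G$, we fix a maximal torus $T$ and a suitable finite set of subtori of $T$. To a chain $\sigma=(S_0\subsetneq\dots\subsetneq S_n)$ of these subtori we attach the stack
\[
\yY_\sigma=\big[\,Y^{S_n}\big/\big(Z_G(S_n)/S_0\big)\big].
\]
Tori are linearly reductive in every characteristic, so $\yY_\sigma$ is smooth over $\oO$, whatever the stabilizers in the special fiber may be. The proof then has two independent steps.

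The first is arithmetic. The crystalline period map is a natural map of complexes defined for all smooth $\oO$-schemes, and we show that it is a quasi-isomorphism for each $\yY_\sigma$. Unlike crystallinity of cohomology groups, this property passes to cones. It therefore holds for the whole diagram.

The second is topological and takes place in characteristic zero. By induction on the dimension of stabilizers, we show that the cohomology of $M$ injects into that of the diagram. The theorem follows, since subrepresentations of crystalline representations are crystalline.

\subsection{Relation to earlier work}
The closest results are those of \cite{KP,GKP}, where it is shown that smooth Hodge-proper stacks over $\oO$ have crystalline cohomology. A version in low degrees, which applies to some singular schemes, is also proved in \cite{GKP}. Our Theorem~\ref{thm:stack} is a variant of these results. We prove it directly in the form that we need, using complete intersections in the manner of Godeaux--Serre \cite{Ser}, Totaro \cite{Tot} and Antieau--Bhatt--Mathew \cite{ABM}.

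The topological lemmas use ideas from the theory of transformation groups. The passage from a compact group to the normalizer of its maximal torus appears in work on the Conner conjecture \cite{Oli}. Diagrams indexed by chains of subtori are used in rational equivariant homotopy theory \cite{Gre}. Our contribution is to realize such a diagram by smooth stacks over $\oO$ to which the period isomorphism applies.

\subsection{Layout of the paper}
In \S\ref{sec:background} we recall the facts we need about reductive quotients and the period map. In \S\ref{sec:type} we introduce stacks of crystalline type and show that smooth stacks with a projective quotient are examples. The diagram of rigidified fixed loci is constructed and compared with $M$ in \S\ref{sec:diagram}. The main theorem and its applications are deduced in \S\ref{sec:main}.

\subsection{Notation and conventions}
\begin{itemize}
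\item[--] A representation is crystalline if and only if its restriction to inertia is. Crystalline representations are stable under subquotients, duals and Tate twists \cite{Fon}. From now on we replace $K$ by the completion of its maximal unramified extension. The residue field $k$ is then algebraically closed, reductive $\oO$-groups are split, and $\Kb$ is isomorphic to $\bC$ as a field.
\item[--] We write $\Gamma=\mathrm{Gal}(\Kb/K)$ and $W=W(k)$. Fontaine's rings are $\Ac$ and $\Bc=\Ac[1/t]$.
\item[--] A \emph{smooth scheme} is a smooth separated $\oO$-scheme of finite type. Reductive group schemes have connected fibers.
\item[--] For a $K$-variety $X$, $H^i(X)$ means $H^i_{\et}(X_{\Kb},\bQ_p)$, and similarly for $H^i_c$ and $IH^i$.
\item[--] Complexes are objects of derived $\infty$-categories. Limits and fibers are homotopy limits and homotopy fibers, and $\hot$ is the derived $p$-completed tensor product. A complex is \emph{$m$-coconnective} if its cohomology vanishes in degrees less than $m$.
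\end{itemize}

\section{Reductive Quotients and the Period Map}\label{sec:background}

Here we state the results from invariant theory and $p$-adic Hodge theory on which the paper relies.

\subsection{Quotients over $\oO$}

\begin{definition}[Projective quotient]\label{def:quot}
Let a reductive group scheme $G$ act on a smooth scheme $Y$. A \emph{projective quotient} of $Y$ is an invariant affine morphism $q\colon Y\to M$ to a projective $\oO$-scheme such that $\oO_M=(q_*\oO_Y)^G$.
\end{definition}

For example, let $X$ be a projective $\oO$-scheme with a $G$-linearized ample line bundle, and suppose that $X^{ss}$ is smooth over $\oO$. Then $X^{ss}\to X/\!\!/G$ is a projective quotient. Forming invariants commutes with flat base change, so the generic fiber of a projective quotient is a good quotient in the usual sense.

\begin{proposition}[\cite{Ses,Alp}]\label{prop:ses}
Let $G$ be a reductive group scheme acting on an $\oO$-algebra $A$ of finite type.
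\begin{enumerate}
\item $A^G$ is of finite type over $\oO$, and $\Spec A\to\Spec A^G$ is surjective.
\item Two geometric points of $\Spec A$ have the same image in $\Spec A^G$ if and only if their orbit closures meet.
\item If $A\to A'$ is an equivariant surjection, then $(A')^G$ is finite over $A^G$.
\item If $G$ is a closed subgroup of $\PGL_n$, then the fppf quotient $\PGL_n/G$ is an affine scheme.
\end{enumerate}
\end{proposition}

\subsection{The period map for smooth schemes}
For a smooth scheme $Z$, set
\begin{gather*}
\sE(Z)=\RG_{\et}(Z_{\Kb},\bZ_p),\qquad \sD(Z)=\RG_{\mathrm{cris}}(Z_k/W),\\
\sC(Z)=\big(\sD(Z)\hot_W\Ac\big)[1/t].
\end{gather*}
The group $\Gamma$ acts on $\sC(Z)$ through $\Ac$. Since $\Ac$ is flat over $W$, all three complexes are $0$-coconnective.

\begin{theorem}[\cite{BMS}]\label{thm:bms}
There is a $\Gamma$-equivariant map
\[
\rho_Z\colon \sE(Z)\otimes_{\bZ_p}\Bc\longrightarrow \sC(Z),
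\]
natural in the smooth scheme $Z$, which is a quasi-isomorphism when $Z$ is proper.
\end{theorem}

The theorem is usually stated for proper $Z$ only, so we recall why the map exists in general. Let $\mathfrak{Z}$ be the $p$-adic completion of $Z_{\oO_{\bC_p}}$, with adic generic fiber $\mathfrak{Z}_\eta$. Then $\rho_Z$ is the $\Bc$-linear extension of
\begin{multline*}
\sE(Z)\longrightarrow \RG_{\mathrm{pro}\et}(\mathfrak{Z}_\eta,\mathbb{A}_{\inf})[1/\mu]\simeq \RG(\mathfrak{Z},A\Omega_{\mathfrak{Z}})[1/\mu]\\
\longrightarrow \RG_{\mathrm{cris}}(Z_{\oO_{\bC_p}/p}/\Ac)[1/t]\simeq\sC(Z).
\end{multline*}
The first arrow is pullback. The next two are given by \cite[Theorems~14.1 and~12.1]{BMS}, which concern arbitrary smooth formal schemes; here $\mu$ and $t$ differ by a unit of $\Ac$. These maps are natural at the level of complexes, by \cite[\S12.2]{BMS} or by the prismatic description in \cite{BS}.

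For the last identification, a fixed power $\varphi^n$ of the Frobenius of $Z_{\oO/p}$ factors through $Z_k$. This gives natural equivariant maps
\[
\sD(Z)\hot_W\Ac\longleftarrow \sD(Z)\hot_{W,\varphi^n}\Ac\longrightarrow \RG_{\mathrm{cris}}(Z_{\oO_{\bC_p}/p}/\Ac).
\]
Both are induced by iterated relative Frobenius morphisms of smooth schemes, so both are invertible after inverting $p$; see \cite[Theorem~1.3]{BO} and the proof of \cite[Proposition~13.21]{BMS}. For proper $Z$, the resulting map is the comparison isomorphism of \cite[Theorem~14.6]{BMS}.

\subsection{The period map for quotient stacks}\label{sub:stacks}
Each cohomology group of the totalization of a cosimplicial $0$-coconnective complex depends on finitely many terms. Such totalizations therefore commute with flat base change and filtered colimits. It follows that $\sE\otimes\Bc$ and $\sC$, like $\sE$ and $\sD$, satisfy \'etale descent. They then satisfy descent for smooth surjections, since these have sections \'etale locally.

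Let a reductive group $L$ act on a smooth scheme $Z$, and put $\zZ=[Z/L]$. For $\mathsf{F}=\sE,\sD,\sC$ we define
\[
\mathsf{F}(\zZ)=\Tot \mathsf{F}(Z\times L^\bullet)
\]
using the bar construction. We again have $\sC(\zZ)=(\sD(\zZ)\hot_W\Ac)[1/t]$ and a map $\rho_\zZ$. All of these are functorial in the pair $(Z,L)$. By descent, they can also be computed from the \v{C}ech nerve of any smooth surjection from a smooth scheme to $\zZ$.

\section{Stacks of Crystalline Type}\label{sec:type}

We now isolate a property of stacks which implies that their cohomology is crystalline and which is inherited by finite diagrams. We then verify it for stacks with a projective quotient.

\subsection{Finite diagrams}

\begin{definition}[Stack of crystalline type]
The stack $\zZ=[Z/L]$ is \emph{of crystalline type} if $\rho_\zZ$ is a quasi-isomorphism and each $H^i(\sD(\zZ))$ is a finitely generated $W$-module.
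\end{definition}

\begin{proposition}\label{prop:limit}
Let $I$ be a finite poset and $I'\subseteq I$ a possibly empty subposet. Let $\sigma\mapsto(Z_\sigma,L_\sigma)$ be a contravariant diagram of pairs indexed by $I$, such that each $\zZ_\sigma=[Z_\sigma/L_\sigma]$ is of crystalline type. Put
\[
\sE_0=\fib\Big(\lim_{\sigma\in I}\sE(\zZ_\sigma)\longrightarrow\lim_{\sigma\in I'}\sE(\zZ_\sigma)\Big).
\]
Then $H^i(\sE_0)[1/p]$ is crystalline for every $i$.
\end{proposition}

\begin{proof}
Define $\sD_0$ in the same way. Finite limits commute with tensor products, completion and localization. The period maps thus give an equivariant quasi-isomorphism
\[
\sE_0\otimes_{\bZ_p}\Bc\simeq(\sD_0\hot_W\Ac)[1/t].
\]
The groups $H^i(\sD_0)$ are finitely generated over $W$. Hence the modules $H^i(\sD_0)\otimes_W\Ac$ are derived $p$-complete, and the completion on the right can be omitted. Writing $V=H^i(\sE_0)[1/p]$, we obtain
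\[
V\otimes_{\bQ_p}\Bc\simeq H^i(\sD_0)\otimes_W\Bc .
\]
The right side has a finite basis of $\Gamma$-invariant vectors, so $V$ is crystalline.
\end{proof}

\subsection{Schemes with small boundary}

\begin{definition}[$m$-equivalence]
A morphism of smooth schemes $P\to Q$ is an \emph{$m$-equivalence} if the cones of both maps
\[
\RG_{\et}(Q_{\Kb},\mathbb{F}_p)\to\RG_{\et}(P_{\Kb},\mathbb{F}_p),\qquad \RG_{\mathrm{dR}}(Q_k/k)\to\RG_{\mathrm{dR}}(P_k/k)
\]
are $m$-coconnective.
\end{definition}

A composite of $m$-equivalences is an $m$-equivalence.

\begin{lemma}\label{lem:equiv}
Let $P\to Q$ be an $m$-equivalence with $P$ proper. Then the cone of $\rho_Q$ is $m$-coconnective. For $i<m$, the $W$-module $H^i(\sD(Q))$ is finitely generated and $H^i(Q_K)$ is crystalline.
\end{lemma}

\begin{proof}
The complexes $\sE$, $\sD$ and $\sD\hot_W\Ac$ are derived $p$-complete. Their reductions modulo $p$ are, respectively, \'etale cohomology with $\mathbb{F}_p$ coefficients, de Rham cohomology of the special fiber, and the tensor product of the latter with $\Ac/p$ over $k$. A derived $p$-complete complex is $m$-coconnective if its reduction is. So the cones of $\mathsf{F}(Q)\to\mathsf{F}(P)$ are $m$-coconnective for $\mathsf{F}=\sE,\sD,\sC$. All three assertions now follow from the corresponding facts for $P$.
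\end{proof}

\begin{definition}[Small boundary]
A smooth scheme $Q$ of pure relative dimension $d$ has \emph{boundary of codimension at least $c$} if it is an open subscheme of a projective $\oO$-scheme $\Qb$ with $\dim(\Qb_k\setminus Q_k)\le d-c$.
\end{definition}

By semicontinuity, the same bound then holds on the generic fiber. We fix a very ample line bundle $\oO(1)$ on $\Qb$.

\begin{lemma}\label{lem:vanishing}
Suppose that $Q$ has boundary of codimension at least $c$, where $d\ge c\ge 2$. Let $\mathcal{F}$ be a vector bundle on $Q_k$. Then $H^b(Q_k,\mathcal{F}(-e))=0$ for $b\le c-2$ and all sufficiently large $e$.
\end{lemma}

\begin{proof}
Let $j\colon Q_k\to\Qb_k$ be the inclusion. If $x\in Q_k$ specializes to a point $z$ of the boundary, then
\[
\operatorname{depth}\mathcal{F}_x+\dim\oO_{\overline{\{x\}},z}=d-\dim\overline{\{z\}}\ge c .
\]
By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, the sheaves $R^bj_*\mathcal{F}$ are therefore coherent for $b\le c-2$. Put $\mathcal{K}=\tau_{\le c-2}Rj_*\mathcal{F}$.

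We claim that the local cohomology $\RG_x(\mathcal{K})$ is $c$-coconnective for each closed point $x$. For $x\in Q_k$ this holds because $d\ge c$. For $x$ in the boundary we have $\RG_x(Rj_*\mathcal{F})=0$, so
\[
\RG_x(\mathcal{K})\simeq\RG_x(\tau_{\ge c-1}Rj_*\mathcal{F})[-1],
\]
and the claim follows.

By local duality, the Grothendieck dual $\mathcal{K}^\vee$ has cohomology sheaves only in degrees $\le -c$. Serre duality and Serre vanishing give
\[
H^b(\Qb_k,\mathcal{K}(-e))^*\simeq H^{-b}(\Qb_k,\mathcal{K}^\vee(e))=0
\]
for $b<c$ and $e\gg0$. For $b\le c-2$, the group $H^b(\Qb_k,\mathcal{K}(-e))$ is equal to $H^b(Q_k,\mathcal{F}(-e))$.
\end{proof}

\begin{proposition}\label{prop:lefschetz}
If $Q$ has boundary of codimension at least $c\ge3$, then there is a $(c-2)$-equivalence $P\to Q$ with $P$ smooth and projective.
\end{proposition}

\begin{proof}
We use induction on the dimension of $\Qb_k\setminus Q_k$. If this set is empty, then $Q=\Qb$ by properness and we take $P=Q$. Otherwise $d\ge c$. By Lemma~\ref{lem:vanishing}, we may choose $e$ so that
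\begin{equation}\label{eq:van}
H^b(Q_k,\Omega^a_{Q_k}(-je))=0\qquad(a\ge0,\ j\ge1,\ b\le c-2).
\end{equation}
Choose a form $f$ of degree $e$ over $\oO$ which is general over both $k$ and $K$. This is possible because $k$ is infinite and the lifts of any given form over $k$ are Zariski dense among forms over $K$. By Bertini's theorem on both fibers, $Q'=Q\cap\{f=0\}$ is smooth of pure relative dimension $d-1$. The dimension of the boundary drops as well, so $Q'$ again has boundary of codimension at least $c$. It is enough to prove that $Q'\to Q$ is a $(c-2)$-equivalence.

On the generic fiber, the Lefschetz theorem for a general hyperplane section of a smooth quasi-projective variety \cite[Part~II, \S5.1]{GM} shows that the cone in \'etale cohomology is $(d-1)$-coconnective.

We turn to the special fiber and omit the subscript $k$. Put $\mathcal{N}^a=\Omega^a_Q(\log Q')(-e)$. There are exact sequences
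\begin{gather}
0\to\mathcal{N}^a\to\Omega^a_Q\to\Omega^a_{Q'}\to0,\label{eq:s1}\\
0\to\Omega^{a+1}_Q(-e)\to\mathcal{N}^{a+1}\to\Omega^a_{Q'}(-e)\to0.\label{eq:s2}
\end{gather}
We show by induction on $a$ that
\begin{equation}\label{eq:N}
H^b(\mathcal{N}^a(-je))=0\qquad(j\ge0,\ a+b\le c-2).
\end{equation}
For $a=0$ this is a case of \eqref{eq:van}. Assume it for $a$. Then \eqref{eq:s1} and \eqref{eq:van} give $H^b(\Omega^a_{Q'}(-je))=0$ for $j\ge1$ and $a+b\le c-3$. Now \eqref{eq:s2} and \eqref{eq:van} give \eqref{eq:N} for $a+1$.

The complex $\mathcal{N}^\bullet$ is the kernel of the restriction map of de Rham complexes. By \eqref{eq:N}, $\RG(\mathcal{N}^\bullet)$ is $(c-1)$-coconnective. Hence the cone in de Rham cohomology is $(c-2)$-coconnective.
\end{proof}

\subsection{Stacks with a projective quotient}

\begin{lemma}\label{lem:atlas}
Let a reductive group $L$ act on a connected smooth scheme $Z$ with projective quotient $\pi\colon Z\to N$. For every $c$, there is a smooth surjection $Q_0\to[Z/L]$ such that each term $Q_j$ of its \v{C}ech nerve is a smooth scheme with boundary of codimension at least $c$.
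\end{lemma}

\begin{proof}
Choose a closed embedding $L\subseteq\SL_{n-1}$, and regard $\SL_{n-1}$ as a subgroup of $\SL_n$. Then $L$ is also a closed subgroup of $\PGL_n$. Let $V$ be the space of $n\times s$ matrices, where $s-n+1\ge c+\dim L$ and $s\geq n$. The group $L$ acts on $V$ by left multiplication. Let $U\subseteq\bP(V)$ be the locus of matrices of rank $n$. Its complement has codimension $s-n+1$ in both fibers.

The maximal minors $\delta$ are $L$-invariant, and their nonvanishing loci $U_\delta$ cover $U$. Each $U_\delta$ is equivariantly isomorphic to $\PGL_n\times\mathbb{A}^{n(s-n)}$. By Proposition~\ref{prop:ses}(4), it is an $L$-torsor over an affine scheme. Put
\[
Q_j=[Z\times U^{j+1}/L].
\]
These form the \v{C}ech nerve of the smooth surjection $Q_0\to[Z/L]$.

To compactify $Q_j$, let
\[
\Qb_j=\Proj_N\bigoplus_{e\ge0}\Big(\pi_*\oO_Z\otimes H^0\big(\bP(V)^{j+1},\oO(e,\dots,e)\big)\Big)^L .
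\]
By Proposition~\ref{prop:ses}(1), this is projective over $N$, hence over $\oO$. By the same result, the semistable locus of $Z\times\bP(V)^{j+1}$ surjects onto it.

Consider the open subset of $\Qb_j$ where at least one of the products of minors $\delta_0\otimes\dots\otimes\delta_j$ is nonzero. Its preimage is $Z\times U^{j+1}$. For an affine open $N'\subseteq N$, the scheme $\pi^{-1}(N')\times U_{\delta_0}\times\dots\times U_{\delta_j}$ is affine and maps equivariantly to $U_{\delta_0}$. By descent, it is an $L$-torsor over an affine scheme, which must be the spectrum of its ring of invariants. Hence the open subset just considered is $Q_j$. In particular $Q_j$ is a smooth scheme, of relative dimension
\[
d=\dim Z+(j+1)\dim\bP(V)-\dim L,
\]
where all dimensions are relative to $\oO$.

The boundary $\Qb_j\setminus Q_j$ is the image of an open subset of $Z\times(\bP(V)^{j+1}\setminus U^{j+1})$. Its special fiber thus has dimension at most $d+\dim L-(s-n+1)\le d-c$.
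\end{proof}

\begin{theorem}\label{thm:stack}
If a reductive group $L$ acts on a smooth scheme $Z$ with a projective quotient, then $[Z/L]$ is of crystalline type.
\end{theorem}

\begin{proof}
The group $L$ preserves each connected component of $Z$, and each component has a projective quotient. So we may assume that $Z$ is connected. Fix $c\ge3$ and take the \v{C}ech nerve $Q_\bullet$ of Lemma~\ref{lem:atlas}. By Proposition~\ref{prop:lefschetz} and Lemma~\ref{lem:equiv}, the cone of each $\rho_{Q_j}$ is $(c-2)$-coconnective, and $H^i(\sD(Q_j))$ is finitely generated for $i<c-2$. Both properties pass to the totalization, and so they hold for $[Z/L]$ by \S\ref{sub:stacks}. Now let $c$ tend to infinity.
\end{proof}

\section{The Diagram of Rigidified Fixed Loci}\label{sec:diagram}

This section attaches a finite diagram of stacks of crystalline type to a projective quotient, and proves that the diagram detects the cohomology of the quotient.

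\subsection{Construction}

\begin{setup}\label{setup}
Let a reductive group $G$ act on a smooth scheme $Y$ with projective quotient $q\colon Y\to M$. Fix a split maximal torus $T\subseteq G$. Subtori of $T$ over $\oO$ correspond bijectively to subtori of $T_{\Kb}$. Let $\Sigma$ be the set of those which occur as the identity component of the stabilizer in $T$ of a point of $Y(\Kb)$. It is finite, since $Y$ is covered by finitely many invariant affine open sets and each of these embeds in a representation.

For $S\in\Sigma$, the centralizer $L_S=Z_G(S)$ is reductive. It acts on the fixed locus $Y^S$, which is smooth over $\oO$ by \cite[Proposition~A.8.10]{CGP}.
\end{setup}

The next lemma is due to Luna \cite{Lun75} in characteristic zero and to Bate--Geranios--Martin \cite{BGM} in characteristic $p$. Over a general base it is proved in \cite{IN}. We include the short argument in our case.

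\begin{lemma}\label{lem:finite}
The scheme $\Spec_M(q_*\oO_{Y^S})^{L_S}$ is finite over $M$. In particular, it is a projective quotient of $Y^S$.
\end{lemma}

\begin{proof}
The question is local on $M$. We may thus assume that $Y$ is a closed invariant subscheme of a representation $V$ of $G$ on a finite free $\oO$-module. By Proposition~\ref{prop:ses}(3), it is enough to show that $\oO[V^S]^{L_S}$ is finite over $\oO[V]^G$.

Both are finitely generated graded algebras, equal to $\oO$ in degree zero. By the graded Nakayama lemma and Proposition~\ref{prop:ses}(1), it suffices to prove the following: if all homogeneous $G$-invariants of positive degree vanish at a geometric point $v$ of $V^S$, then so do all homogeneous $L_S$-invariants of positive degree.

We may assume that $v\ne0$. By Proposition~\ref{prop:ses}(2), the closure of the $G$-orbit of $v$ contains $0$. Kempf's theorem \cite{Kem} provides a parabolic subgroup which contains the stabilizer of $v$, and all of whose maximal tori contain a one-parameter subgroup driving $v$ to $0$. Choose such a maximal torus containing $S$. It lies in $L_S$, so the closure of the $L_S$-orbit of $v$ also contains $0$.
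\end{proof}

By Luna's slice theorem \cite{Lun73}, the stabilizer of a point of $Y(\Kb)$ is conjugate into the stabilizer of a point of the closed orbit in its fiber. Every torus in $G_{\Kb}$ is conjugate into $T_{\Kb}$. Together these facts give
\begin{equation}\label{eq:Mr}
M_r=\bigcup_{S\in\Sigma,\ \dim S\ge r}q(Y^S_K).
\end{equation}
This set is closed by Lemma~\ref{lem:finite}.

\begin{definition}[Rigidified fixed loci]
Let $\cC_r$ be the set of nonempty chains $\sigma=(S_0\subsetneq\dots\subsetneq S_n)$ in $\Sigma$ with $\dim S_0\ge r$, ordered by inclusion of chains. Write $\sigma^-=S_0$ and $\sigma^+=S_n$. The torus $\sigma^-$ is central in $L_{\sigma^+}$ and acts trivially on $Y^{\sigma^+}$. We define
\[
\yY_\sigma=\big[\,Y^{\sigma^+}\big/(L_{\sigma^+}/\sigma^-)\big].
\]
\end{definition}

If $\tau\subseteq\sigma$, then $\tau^+\subseteq\sigma^+$ and $\sigma^-\subseteq\tau^-$. We therefore have compatible maps
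\[
Y^{\sigma^+}\to Y^{\tau^+},\qquad L_{\sigma^+}/\sigma^-\to L_{\tau^+}/\tau^- .
\]
They make $\sigma\mapsto\yY_\sigma$ a contravariant diagram of the kind considered in Proposition~\ref{prop:limit}. The groups $L_{\sigma^+}/\sigma^-$ are reductive, so Lemma~\ref{lem:finite} and Theorem~\ref{thm:stack} give the following.

\begin{corollary}\label{cor:type}
Every $\yY_\sigma$ is of crystalline type.
\end{corollary}

The map $q$ induces compatible maps $\yY_\sigma\to M$. For $\sigma\in\cC_r$, the generic fiber of $\yY_\sigma$ maps into $M_r$, by \eqref{eq:Mr}. For $a<b$ we obtain a $\Gamma$-equivariant map
\begin{equation}\label{eq:compare}
\RG_{\et,c}((M_a\setminus M_b)_{\Kb},\bZ_p)\longrightarrow
\sE_{a,b}:=\fib\Big(\lim_{\sigma\in\cC_a}\sE(\yY_\sigma)\to\lim_{\sigma\in\cC_b}\sE(\yY_\sigma)\Big).
\end{equation}
We will study it by means of compact groups.

\subsection{Actions of compact tori}
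In this subsection and the next, spaces are compact Hausdorff, groups are compact Lie groups, and cohomology is sheaf cohomology with coefficients in $\bQ_p$. A space is \emph{acyclic} if it has the cohomology of a point. If a group $H$ acts on a space $X$, we write $X_H^{r}$ for the set of points whose stabilizer has rank at least $r$. This set is closed when a maximal torus of $H$ acts with finitely many stabilizers, which we always assume.

Let a torus $T$ act on $X$. Let $\Sigma$ be any finite set of subtori which includes the identity components of all stabilizers, and define $\cC_r$ as above. Put
\[
\mathsf{R}_\sigma(X)=\Tot\RG\big(X^{\sigma^+}\times(T/\sigma^-)^\bullet\big).
\]
This is the $(T/\sigma^-)$-equivariant cohomology of $X^{\sigma^+}$.

\begin{lemma}\label{lem:torus}
The natural map $\RG(X^r_T/T)\to\lim_{\sigma\in\cC_r}\mathsf{R}_\sigma(X)$ is a quasi-isomorphism.
\end{lemma}

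\begin{proof}
For $\sigma\in\cC_r$, the bar construction defining $\mathsf{R}_\sigma(X)$ maps to $X^r_T/T$. We push forward to this space and check the assertion on stalks, using proper base change in each simplicial degree.

Let $x\in X_T^r$ have stabilizer $T_x$, with identity component $S$. Then $S\in\Sigma$ and $\dim S\ge r$. The stalk of the term indexed by $\sigma$ at the orbit of $x$ is
\[
F(\sigma)=\begin{cases}\RG\big(B(T_x/\sigma^-)\big)&\text{if }\sigma^+\subseteq S,\\ 0&\text{otherwise.}\end{cases}
\]
The poset $\cC_r$ is the poset of faces of a finite simplicial complex. So the limit of $F$ has a spectral sequence whose first page is the simplicial cochain complex, with terms $\bigoplus_{|\sigma|=m+1}H^j(F(\sigma))$.

The chains with $\sigma^+\subseteq S$ form a cone with apex $\{S\}$. Apart from the apex, they occur in pairs $\sigma$, $\sigma\cup\{S\}$ with $S\notin\sigma$. The two chains in a pair have the same smallest element, so $F(\sigma)\to F(\sigma\cup\{S\})$ is a quasi-isomorphism. The cochains which vanish on the apex thus form the shifted cone of an isomorphism, which is acyclic. It follows that
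\[
\lim F\simeq F(\{S\})=\RG\big(B(T_x/S)\big).
\]
This is $\bQ_p$, generated by the unit, because $T_x/S$ is finite.
\end{proof}

\begin{corollary}\label{cor:acyclic}
Let a torus $T$ act smoothly on an acyclic compact manifold $A$. If $r\le\dim T$, then $A^r_T/T$ is acyclic.
\end{corollary}

\begin{proof}
Choose $\Sigma$ so that it also contains $T$. By Smith theory \cite[Chapter~III, \S10]{Bre}, $A^S$ is acyclic for every subtorus $S$. Hence $\mathsf{R}_\sigma(\mathrm{pt})\to\mathsf{R}_\sigma(A)$ is a quasi-isomorphism for all $\sigma$. Now apply Lemma~\ref{lem:torus} to $A$ and to a point.
\end{proof}

\subsection{Actions of compact connected groups}

\begin{lemma}\label{lem:normalizer}
Let $H$ be a compact connected Lie group acting on $X$. Let $T$ be a maximal torus of $H$, with normalizer $N$. For every $r$, the map $X^r_T/N\to X^r_H/H$ induces an isomorphism in cohomology.
\end{lemma}

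\begin{proof}
We use induction on $\dim H$. By proper base change, it is enough to show that every fiber is acyclic.

Let $x\in X$ have stabilizer $J$, of rank at least $r$. Put $A=H/N$. This manifold is acyclic, since the Weyl group has no invariants of positive degree in $H^*(H/T)$. A point $hx$ lies in $X_T^r$ if and only if $J\cap h^{-1}Nh$ has rank at least $r$. This intersection is the stabilizer in $J$ of the point $h^{-1}N\in A$. The fiber over the orbit of $x$ is therefore $A^r_J/J$.

If $J=H$, the fiber is a point. Otherwise $\dim J<\dim H$, because $H$ is connected. Let $J^\circ$ be the identity component of $J$, let $T'$ be a maximal torus of $J^\circ$, and let $N'$ be its normalizer in $J^\circ$. Since $\dim T'\ge r$, the space $A^r_{T'}/T'$ is acyclic by Corollary~\ref{cor:acyclic}. The quotient of an acyclic space by a finite group is acyclic, so $A^r_{T'}/N'$ is acyclic. By the inductive hypothesis for $J^\circ$ acting on $A$, the same is true of $A^r_{J^\circ}/J^\circ$. Finally $A^r_J=A^r_{J^\circ}$, so $A^r_J/J$ is a quotient of this last space by a finite group.
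\end{proof}

\subsection{Comparison with the quotient}
We return to Setup~\ref{setup}.

\begin{theorem}\label{thm:inject}
For $0\le a<b$ and every $i$, the map $H^i_c(M_a\setminus M_b)\to H^i(\sE_{a,b})[1/p]$ induced by \eqref{eq:compare} is injective.
\end{theorem}

\begin{proof}
Fix an isomorphism $\Kb\simeq\bC$. By Artin's comparison theorem, we may work with complex points and the classical topology. Choose a maximal compact subgroup $G_c\subseteq G(\bC)$ such that $T_c=G_c\cap T(\bC)$ is a maximal torus of $G_c$. Let $N_c$ be the normalizer of $T_c$.

We first write $M(\bC)$ as a quotient by $G_c$. Since $q$ is affine and $M$ is projective, we can find an ample line bundle $\mathcal{L}$ on $M_\bC$, sections $s_1,\dots,s_m$ of $\mathcal{L}$ with no common zero, and a finite-dimensional $G$-stable space $V^*$ of sections of $q^*\mathcal{L}$ containing the $s_j$, such that the functions $v/s_j$ with $v\in V^*$ generate the coordinate ring of $\{s_j\neq0\}\subseteq Y_\bC$ for each $j$. This embeds $Y_\bC$ as a closed invariant subvariety of the saturated open subset $\bigcup_j\{s_j\ne0\}$ of $\bP(V)^{ss}$.

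Let $X$ be the intersection of $Y(\bC)$ with the zero set of the moment map for a $G_c$-invariant Hermitian form on $V$. By the Kempf--Ness theorem \cite{KN,Kir84}, $X$ is compact and $X/G_c\to M(\bC)$ is a homeomorphism. Moreover, each $x\in X$ has closed orbit in $Y_\bC$, and its stabilizer in $G(\bC)$ is the complexification of its stabilizer in $G_c$. Thus
\[
M_r(\bC)=X^r_{G_c}/G_c\qquad\text{for all }r.
\]

Identify each torus in $\Sigma$ with its maximal compact subgroup. Then $\Sigma$ includes the identity components of all stabilizers of $T_c$ on $X$. The inclusions
\[
X^{\sigma^+}\subseteq Y^{\sigma^+}(\bC),\qquad T_c/\sigma^-\subseteq(L_{\sigma^+}/\sigma^-)(\bC)
\]
give maps $\sE(\yY_\sigma)[1/p]\to\mathsf{R}_\sigma(X)$. These are natural in $\sigma$ and compatible with the projections to $M(\bC)$. Combining them with Lemma~\ref{lem:torus}, we obtain maps
\[
H^i\big(X^a_{G_c}/G_c,\,X^b_{G_c}/G_c\big)\longrightarrow H^i(\sE_{a,b})[1/p]\longrightarrow H^i\big(X^a_{T_c}/T_c,\,X^b_{T_c}/T_c\big).
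\]
The first is the map in the statement, and the composite is pullback along the projection of pairs.

By Lemma~\ref{lem:normalizer} and the five lemma, the group on the left is isomorphic under pullback to $H^i(X^a_{T_c}/N_c,X^b_{T_c}/N_c)$. The latter is the subspace of invariants of the finite group $N_c/T_c$ in the group on the right. So the composite is injective, and hence so is the first map.
\end{proof}

\section{Cohomology of Quotients and Moduli Spaces}\label{sec:main}

We now combine the two preceding sections and apply the result to moduli spaces. The notation is that of Setup~\ref{setup}.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For all $0\le a<b$ and all $i$, the representation $H^i_c(M_a\setminus M_b)$ is crystalline. In particular, $H^i(M_K)$ is crystalline.
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:type} and Proposition~\ref{prop:limit}, $H^i(\sE_{a,b})[1/p]$ is crystalline. By Theorem~\ref{thm:inject}, it contains $H^i_c(M_a\setminus M_b)$ as a subrepresentation. For the last assertion, take $a=0$ and $b>\dim T$.
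\end{proof}

\begin{corollary}\label{cor:stable}
The representations $H^i_c(M^s)$ and $H^i(M^s)$ are crystalline.
\end{corollary}

\begin{proof}
The first is the case $(a,b)=(0,1)$ of Theorem~\ref{thm:main}. By Luna's slice theorem, $M^s$ has finite quotient singularities, so it satisfies Poincar\'e duality with $\bQ_p$ coefficients. On each connected component, $H^i$ is therefore a Tate twist of the dual of a compactly supported cohomology group.
\end{proof}

\subsection{Intersection cohomology}

\begin{proposition}\label{prop:IH}
The representations $IH^i(M_K)$ are crystalline.
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected. Its special fiber is nonempty, since $q$ is surjective and $M$ is projective. So $Y$ has an $\oO$-point and $Y_K$ is geometrically irreducible.

Take $c>i+2$, and let $Q\subseteq\Qb$ be the schemes $Q_0\subseteq\Qb_0$ constructed in Lemma~\ref{lem:atlas} for the action of $G$ on $Y$. Then $f\colon\Qb_K\to M_K$ is a projective surjection of normal, geometrically irreducible varieties. The boundary of $Q_K$ has codimension at least $c>i$, so $IH^i(\Qb_K)\simeq H^i(Q_K)$. This representation is crystalline by Proposition~\ref{prop:lefschetz} and Lemma~\ref{lem:equiv}.

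By the decomposition theorem \cite{BBD}, the perverse Leray spectral sequence of $f$ for the intersection complex degenerates, and the perverse direct images are semisimple over $\Kb$. Consider the perverse direct image in degree $\dim M_K-\dim\Qb_K$. Its canonical summand with full support is the intermediate extension of the local system given by $f_*\bQ_p$ on a dense open set. This local system contains the constant sheaf, compatibly with $\Gamma$. Hence $IH^i(M_K)$ is a subquotient of $IH^i(\Qb_K)$ as a representation of $\Gamma$.
\end{proof}

\subsection{Applications}

\begin{corollary}\label{cor:examples}
Let $p$ be any prime and $K$ a finite extension of $\bQ_p$. The following moduli spaces over $K$ have crystalline cohomology and intersection cohomology, and their stable loci have crystalline cohomology:
\begin{enumerate}
\item the GIT moduli space of semistable hypersurfaces of degree $d$ in $\bP^n$;
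\item the moduli space of semistable representations of a quiver without oriented cycles, for any dimension vector and stability parameter;
\item the moduli space of semistable vector bundles of any rank and degree on a smooth projective geometrically connected curve with good reduction.
\end{enumerate}
In cases \emph{(2)} and \emph{(3)}, for every $m$, the locus of objects with exactly $m$ Jordan--H\"older factors has crystalline compactly supported cohomology.
\end{corollary}

\begin{proof}
In each case we exhibit a smooth scheme with a projective quotient over $\oO$.

For (1), take the semistable locus of $\SL_{n+1}$ in the projective space of forms of degree $d$.

For (2), take the semistable locus in the affine space of representations, with $G=(\prod_v\GL_{d_v})/\mathbb{G}_m$, as in \cite{Kin}. The quotient is the projective spectrum of a finitely generated ring of semi-invariants. Its degree zero part is $\oO$, because the quiver has no oriented cycles.

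For (3), let $C$ be a smooth projective model of the curve. After a twist, the moduli space over $\oO$ is the projective quotient by $\SL_N$ of an open subset $Y$ of a Quot scheme \cite{Lan}. The points of $Y$ are quotients $\oO_C^N\to E$ on the fibers of $C$, with $E$ semistable and $H^1(E)=0$. If $F$ is the kernel, then the obstruction space $H^1(F^\vee\otimes E)$ is a quotient of $H^1(E)^N=0$. So $Y$ is smooth over $\oO$.

In (2) and (3), a polystable object with $m$ stable summands has stabilizer of rank $m-1$. The locus in the last assertion is thus $M_{m-1}\setminus M_m$. Now apply Theorem~\ref{thm:main}, Corollary~\ref{cor:stable} and Proposition~\ref{prop:IH}.
\end{proof}

\begin{remark}
The proof realizes the Dieudonn\'e module of $H^i(M_K)$ inside the crystalline cohomology of the special fiber of the diagram $(\yY_\sigma)$. We expect it to be isomorphic to the rigid cohomology of $M_k$, but we do not prove this. It would require a form of Lemma~\ref{lem:normalizer} in characteristic $p$.
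\end{remark}

\end{document}
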